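\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theoremalph}{Theorem}
\renewcommand*{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{The Bieri--Neumann--Strebel invariant\\ of large-type Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Bieri--Neumann--Strebel invariant $\Sigma^1$ of every Artin group of large type. The answer is a finite recursive condition on the defining graph. The main tool is an extension theorem for partial actions, which we deduce from the systolic geometry of the Artin complex.

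A related curvature argument proves the $\Sigma^1$-conjecture for every Artin group with no label equal to $4$. In both classes, we determine exactly which groups have a finitely generated commutator subgroup.

\medskip
{\footnotesize\noindent\emph{Key words.} Artin groups; BNS invariant; systolic complexes.}
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a finite simplicial graph with vertex set $S$, in which each edge $st$ carries an integer label $m_{st}\geq 2$. It defines the \textbf{Artin group}
$$A_S=\langle S \mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}} \text{ for each edge } st\rangle .$$
This group is of \textbf{large type} if no label equals $2$. A subset $T\subset S$ generates a \textbf{standard parabolic subgroup} $A_T$, which is the Artin group of the induced subgraph $\Gamma_T$ \cite{vdL}.

Given a non-zero character $\chi\colon A_S\to\mathbb R$, consider the subgraph of the Cayley graph spanned by the elements $g$ with $\chi(g)\geq0$. The \textbf{Bieri--Neumann--Strebel invariant} $\Sigma^1(A_S)$ consists of the classes $[\chi]$, up to positive scaling, for which this subgraph is connected. It is an open subset of the sphere of all such classes. A subgroup $N$ containing $[A_S,A_S]$ is finitely generated if and only if $\Sigma^1(A_S)$ contains every class that vanishes on $N$ \cite{BNS}. This paper concerns the following problem, whose study goes back to Meier \cite{Meier}.

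\begin{question*}
What is $\Sigma^1(A_S)$? In particular, when is $[A_S,A_S]$ finitely generated?
\end{question*}

Write $S_\chi=\{s\in S\mid\chi(s)\neq0\}$. An edge $st$ is \textbf{dead} if its label is even and at least $4$, and $\chi(s)=-\chi(t)\neq0$. The \textbf{living subgraph} is $\Gamma_{S_\chi}$ with its dead edges removed. A subset of $S$ is \textbf{dominant} if every other vertex has a neighbour in it. It is known that $[\chi]\in\Sigma^1(A_S)$ forces $S_\chi$ to be dominant, and that dominance together with connectedness of the living subgraph implies $[\chi]\in\Sigma^1(A_S)$ \cite{Meier,MMV}. The \textbf{$\Sigma^1$-conjecture} of Almeida and Kochloukova \cite{AK,Almeida} is the statement that this sufficient condition is also necessary.

This statement has been proved for right-angled Artin groups \cite{MV}, for trees \cite{MMV}, for graphs of circuit rank at most two \cite{AK,Almeida}, and for certain even Artin groups \cite{Kochloukova}, among others. The widest families in the literature are those of Escart\'in-Ferrer and Mart\'inez-P\'erez \cite{EMP,EF}. They assume either that one prime divides $m/2$ for all even labels $m>2$, or that the graph is \emph{balanced}, which is a restriction on its cycles of even labels. For two-dimensional Artin groups, which include those of large type, the higher invariants $\Sigma^n$, $n\geq2$, are computed in \cite{EF}. Finite generation of the commutator subgroup is left open there.

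\bigskip

We answer the question for all Artin groups of large type. For disjoint subsets $I,J\subset S$, let $E(I,J)$ be the set of edges joining $I$ to $J$.

\begin{definition*}
Let $n\geq2$. The pair $(I,J)$ is \textbf{$n$-separable} if $E(I,J)$ is empty, or if $I\cup J$ has a partition such that:
\begin{itemize}
\item each edge of $E(I,J)$ with both ends in one part has label divisible by $2n$;
\item each other edge of $E(I,J)$ has label greater than $2n$;
\item for all distinct parts $D,D'$, the pair $(I\cap D,J\cap D')$ is $(n+1)$-separable.
\end{itemize}
A \textbf{$\chi$-cut} is a partition of $S_\chi$ into at least two parts such that, for all distinct parts $C,C'$, every edge of $E(C,C')$ is dead and $(C,C')$ is $2$-separable.
\end{definition*}

By the second condition, the recursion stops once $2n$ reaches the largest label. So the existence of a $\chi$-cut is decided by a finite search.

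\begin{theoremalph}\label{thmA}
Let $A_S$ be of large type and let $\chi$ be a non-zero character. Then $[\chi]\in\Sigma^1(A_S)$ if and only if $S_\chi$ is dominant and there is no $\chi$-cut.
\end{theoremalph}

It follows that the complement of $\Sigma^1(A_S)$ is a computable finite union of rational subspheres (Corollary~\ref{cor:spheres}). Without the separability requirement, Theorem~\ref{thmA} would be the conjectured formula. The requirement cannot be dropped when the label $4$ occurs, see Example~\ref{ex:sep}.

\bigskip

To exclude a character from $\Sigma^1$, we construct an action of $A_S$ on a set that extends a prescribed partial action. The difficulty is that the relations of $A_S$ might force some of the prescribed points to coincide. We control this with the \textbf{Artin complex} of Cumplido, Martin and Vaskou \cite{CMV}. They observed that its links are again Artin complexes, proved that it is systolic in large type, and studied intersections of parabolic subgroups by combining convexity with an induction on the rank. We apply their method to a complex built from a partial action, in place of a fixed-point set. It gives the following statement, whose terms are defined in Section~\ref{sec:convex}.

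\begin{theoremalph}\label{thmB}
Let $A_S$ be of large type and let $Z$ be a connected $S$-graph. Suppose that, for each edge $st$ of $\Gamma$, every $\{s,t\}$-component of $Z$ is convex. Then $Z$ embeds in the Schreier graph of an $A_S$-set.
\end{theoremalph}

When the label $2$ is allowed, the Artin complex need not be systolic. Some curvature remains if we use only two parabolic subgroups, one on each side of a set of dead edges. We express it through disc diagrams whose faces are relations of parabolic subgroups, a device due to Appel and Schupp \cite{AS}. No assumption on the dimension is needed.

\begin{theoremalph}\label{thmC}
Let $A_S$ be any Artin group and let $\chi$ be a non-zero character with no dead edge labelled $4$. Then $[\chi]\in\Sigma^1(A_S)$ if and only if $S_\chi$ is dominant and the living subgraph is connected. In particular, the $\Sigma^1$-conjecture holds for every Artin group with no label equal to~$4$.
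\end{theoremalph}

Our application concerns commutator subgroups. An \textbf{odd component} is the vertex set of a connected component of the graph obtained from $\Gamma$ by deleting the edges with even label.

\begin{theoremalph}\label{thmD}
Let $A_S$ be an Artin group.
\begin{itemize}
\item Suppose that no label equals $2$. Then $[A_S,A_S]$ is finitely generated if and only if every odd component is dominant and no two distinct odd components form a $2$-separable pair.
\item Suppose that no label equals $4$. Then $[A_S,A_S]$ is finitely generated if and only if every odd component is dominant and any two distinct odd components are joined by an edge labelled $2$.
\end{itemize}
\end{theoremalph}

We do not obtain a full description when the labels $2$ and $4$ both occur. In particular, Theorem~\ref{thmD} settles the question of \cite{EF} for two-dimensional Artin groups only when one of these labels is absent.

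\bigskip

Section~\ref{sec:rays} describes $\Sigma^1$ in terms of actions on sets, and proves the ``if'' part of Theorem~\ref{thmA} for all Artin groups. Theorem~\ref{thmB} is proved in Section~\ref{sec:convex} and used in Section~\ref{sec:large} to complete the proof of Theorem~\ref{thmA}. Sections~\ref{sec:four} and~\ref{sec:comm} contain the proofs of Theorems~\ref{thmC} and~\ref{thmD}.

\section{Rays and cuts}\label{sec:rays}

Here $A_S$ is an arbitrary Artin group and $\chi$ is a non-zero character. We show how a character outside $\Sigma^1$ produces a cut. We begin with some elementary properties of separability.

\begin{remark}\label{rem:sep}
Separability is symmetric in $I$ and $J$. It passes to pairs $(I',J')$ with $I'\subset I$ and $J'\subset J$, by restricting the partitions. Suppose that $I=\bigsqcup I_i$ and $J=\bigsqcup J_i$, with $E(I_i,J_j)=\emptyset$ for $i\neq j$. If every $(I_i,J_i)$ is $n$-separable, then so is $(I,J)$: take the union of the partitions, using a single part for a pair without edges. Finally, each edge of a $2$-separable pair lies inside a part at some stage of the recursion, so its label is even and at least $4$.
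\end{remark}

\begin{example}\label{ex:sep}
Assume that all labels in $E(I,J)$ are even.
\begin{enumerate}
\item If they are all divisible by $2d$, where $d\geq2$, then $(I,J)$ is $2$-separable. Use the partition $\{I,J\}$ while $n<d$, and a single part when $n=d$.
\item If they are all at least $6$, then $(I,J)$ is $2$-separable. Start with the partition into singletons, and then treat each edge as in the first item.
\item If $E(I,J)$ is a square with labels $4,4,4,6$, then $(I,J)$ is not $2$-separable. The edges labelled $4$ force the four vertices into one part, and $4$ does not divide $6$. If we add both diagonals with label $3$, the character equal to $1$ on $I$ and $-1$ on $J$ has a disconnected living subgraph but no cut.
\end{enumerate}
\end{example}

Groups act on sets on the right. Put $L=\chi(A_S)$. For $s\in S$, let $\bar s=s$ if $\chi(s)\geq0$, and $\bar s=s^{-1}$ otherwise.

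\begin{definition}
A \textbf{ray} in an $A_S$-set $Y$ is a map $y\colon L\cap[0,\infty)\to Y$ such that $y(r)\bar s=y(r+\chi(\bar s))$ for all $r\geq0$ and $s\in S$. The ray \textbf{extends} if it is the restriction of a map $y\colon L\to Y$ with $y(r)g=y(r+\chi(g))$ for all $r\in L$ and $g\in A_S$.

For $s\in S_\chi$, the \textbf{axis} of $s$ is the unique map $y_s\colon L\to Y$ that agrees with the ray for $r\geq0$ and satisfies $y_s(r)s=y_s(r+\chi(s))$ for all $r\in L$.
\end{definition}

If a ray extends, all its axes are equal. The next lemma is a form of Brown's description of $\Sigma^1$ by actions on trees \cite{Brown}.

\begin{lemma}\label{lem:ray}
We have $[\chi]\in\Sigma^1(A_S)$ if and only if every ray in every $A_S$-set extends.
\end{lemma}

\begin{proof}
Let $U$ be the set of elements joined to $1$ by a path in the Cayley graph along which $\chi\geq0$. Following such a path shows that any ray satisfies $y(0)g=y(\chi(g))$ for $g\in U$. If $[\chi]\in\Sigma^1(A_S)$, then $\ker\chi\subset U$ fixes $y(0)$, and $\chi(g)\mapsto y(0)g$ is the required extension.

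Conversely, $H=U\cap\ker\chi$ is a subgroup. Each $r\geq0$ in $L$ equals $\chi(g)$ for some $g\in U$: take a word of value $r$ and move its letters of positive value to the front. If $g,g'\in U$ have the same value, then $gg'^{-1}\in H$. Hence $y(\chi(g))=Hg$, for $g\in U$, defines a ray in $H\backslash A_S$. If it extends, then $H=\ker\chi$. Every element of non-negative value then lies in $HU=U$.
\end{proof}

\begin{lemma}\label{lem:retract}
If the restriction of $\chi$ is not in $\Sigma^1(A_{S_\chi})$, then $[\chi]\notin\Sigma^1(A_S)$.
\end{lemma}

\begin{proof}
A character takes equal values at the ends of an edge with odd label. So the edges leaving $S_\chi$ have even labels, and killing $S\setminus S_\chi$ defines a retraction $A_S\to A_{S_\chi}$. Pull back along it an action containing a ray that does not extend.
\end{proof}

\begin{lemma}\label{lem:axes}
Let $y$ be a ray, and let $st$ be an edge of $\Gamma$ with $s\in S_\chi$.
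\begin{enumerate}
\item If $\chi(t)=0$, then $t$ fixes every point $y_s(r)$.
\item If $\chi(t)\neq0$ and $st$ is not dead, then $y_s=y_t$.
\item If $st$ is dead with label $2k$, then $(\bar s^{-1}\bar t)^k$ fixes every point $y_s(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be central in $A_{\{s,t\}}$. For large $r$ we have $y_s(r)z=y_s(r+\chi(z))$, by reading a word for $z$ along the ray. Since $z$ commutes with $s$, this holds for all $r$. In the third case we take $z=(\bar s^{-1}\bar t)^k=(st)^{\pm k}$, which is central and has value $0$.

In the other two cases there is a central $z$ with $\chi(z)>0$, namely $\bar s$ if $m_{st}=2$ and $(st)^{\pm m_{st}}$ otherwise. For large $j$,
$$y_s(r)\,t\,z^j=y(r+j\chi(z))\,t=y(r+\chi(t)+j\chi(z))=y_s(r+\chi(t))\,z^j .$$
Thus $y_s(r)t=y_s(r+\chi(t))$, which gives both statements.
\end{proof}

\begin{proposition}\label{prop:cut}
If $S_\chi$ is dominant and $[\chi]\notin\Sigma^1(A_S)$, then there is a $\chi$-cut.
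\end{proposition}

\begin{proof}
Take a ray in a set $Y$ that does not extend. By dominance and Lemma~\ref{lem:axes}(1), its axes are not all equal. The set of parameters at which they disagree is bounded above. Choose $r$ in this set so close to its supremum that all axes agree at $r+\chi(\bar s)$ for every $s\in S_\chi$. Partition $S_\chi$ according to the value of $y_s(r)$. There are at least two parts, and the edges between parts are dead by Lemma~\ref{lem:axes}(2).

Fix distinct parts $C,C'$ and a number $\lambda>0$. By Remark~\ref{rem:sep}, it is enough to show that
$$(I_0,J_0)=(C\cap\chi^{-1}(\lambda),\;C'\cap\chi^{-1}(-\lambda))$$
is $2$-separable. We may assume that both sets are non-empty. For $s\in I_0\cup J_0$, let $\hat s$ be the involution of $Y\times\{-,+\}$ that exchanges $(u,-)$ and $(u\bar s,+)$ for all $u\in Y$. Put $o=(y_s(r+\lambda),+)$, which does not depend on $s$.

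For an edge $ab$ with $a\in I_0$ and $b\in J_0$, let $d_{ab}$ be the size of the $\langle\hat a\hat b\rangle$-orbit of $o$. It divides $m_{ab}/2$, by Lemma~\ref{lem:axes}(3). The two alternating words of length $j$ in $\hat a,\hat b$ send $o$ to the same point exactly when $d_{ab}$ divides $j$.

\medskip\noindent
\emph{Claim.} Let $I\subset I_0$, $J\subset J_0$ and $n\geq2$. Suppose that there are points $P,Q$ with the following property. For every $ab\in E(I,J)$ we have $d_{ab}\geq n$, and the alternating words of length $n-1$ ending in $\hat b$ and in $\hat a$ send $o$ to $P$ and to $Q$ respectively. Then $(I,J)$ is $n$-separable.

\medskip
We use descending induction on $n$. For large $n$ the hypothesis forces $E(I,J)=\emptyset$. In general, partition $I\cup J$ into the fibres of the map $a\mapsto P\hat a$, $b\mapsto Q\hat b$. An edge $ab$ lies in one part exactly when $d_{ab}$ divides $n$, that is, when $d_{ab}=n$. In that case $2n$ divides $m_{ab}$. The other edges satisfy $m_{ab}\geq2d_{ab}>2n$. For distinct parts $D,D'$, the points $P\hat a$ and $Q\hat b$ do not depend on $a\in I\cap D$ and $b\in J\cap D'$. So $(I\cap D,J\cap D')$ satisfies the hypothesis for $n+1$, and the claim follows.

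\medskip
The points $o\hat a=(y_a(r),-)$ and $o\hat b=(y_b(r),-)$ are distinct, and they do not depend on $a\in I_0$ and $b\in J_0$. Hence the claim applies to $(I_0,J_0)$ with $n=2$.
\end{proof}

\section{Convexity in the Artin complex}\label{sec:convex}

We now prove Theorem~\ref{thmB}. In this section and the next, $A_S$ is of large type.

An \textbf{$S$-graph} is a graph with oriented edges labelled by $S$, in which each vertex has at most one incoming and at most one outgoing edge with any given label. These are the folded graphs of Stallings \cite{Stallings}. Schreier graphs of $A_S$-sets are examples. An edge labelled $s^{-1}$ means an edge labelled $s$ in the opposite direction. For $T\subset S$, a \textbf{$T$-component} is a connected component of the subgraph formed by all the vertices and the edges labelled in $T$. The \textbf{syllables} of a reduced word, or of a reduced path, are its maximal pieces involving a single generator.

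\begin{definition}
Let $st$ be an edge of $\Gamma$. A \textbf{plane} of type $st$ is the Schreier graph $O$ of a transitive $A_{\{s,t\}}$-set. Its $\{s\}$-components and $\{t\}$-components are its \textbf{lines}.

Let $K$ be a connected subgraph of $O$. A \textbf{detour} is a non-trivial reduced path in $O$ with at most three syllables, whose endpoints lie in $K$ and whose edges and inner vertices do not. We say that $K$ is \textbf{convex in $O$} if there is no detour. Equivalently, $K$ contains every reduced path with at most three syllables whose endpoints it contains. A connected $\{s,t\}$-graph is \textbf{convex} if it is convex in some plane.
\end{definition}

Every plane is convex in itself. To obtain further examples, we use geodesics in dihedral Artin groups. For a reduced word $w$ in $s^{\pm1},t^{\pm1}$, let $p(w)$ be the length of a longest subword of the form $sts\cdots$ or $tst\cdots$, and let $n(w)=p(w^{-1})$.

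\begin{lemma}[Mairesse--Math\'eus \cite{MM}; see also {\cite[Section~2]{HR}}]\label{lem:MM}
If $p(w)+n(w)\leq m_{st}$, then $w$ is a geodesic word in $A_{\{s,t\}}$. If the inequality is strict, then $w$ is the only geodesic word representing its element.
\end{lemma}

For a connected $\{s,t\}$-graph $K$ with a base vertex, let $H_K\leq A_{\{s,t\}}$ be the group of labels of based loops. Let $O_K$ be the plane with vertex set $H_K\backslash A_{\{s,t\}}$. Reading paths from the base vertex gives a map $K\to O_K$.

\begin{lemma}\label{lem:convex}
The map $K\to O_K$ is an embedding with convex image in each of the following cases:
\begin{enumerate}
\item the signs of the letters alternate along every reduced path of $K$;
\item every reduced path of $K$ has at most two syllables;
\item every reduced path of $K$ has at most three syllables, and $m_{st}\geq4$.
\end{enumerate}
\end{lemma}

\begin{proof}
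The number $p(w)+n(w)$ is at most the number of syllables of $w$, and it is at most $2$ if the signs alternate. So in each case the label $w$ of any reduced path in $K$ satisfies $p(w)+n(w)<m_{st}$.

Let $u,u'$ be vertices of $K$. Let $w'$ be a reduced word with at most three syllables, possibly empty, leading from the image of $u$ to the image of $u'$. By the definition of $H_K$, some reduced path in $K$ from $u$ to $u'$ has a label $w$ equal to $w'$ in $A_{\{s,t\}}$. Since $m_{st}\geq3$, Lemma~\ref{lem:MM} shows that $w'$ is geodesic, and hence that $w$ and $w'$ are the same word. The empty word gives injectivity, and the other words give convexity.
\end{proof}

For non-empty $T\subset S$, the simplices of the \textbf{Artin complex} $X_T$ are the cosets $gA_U$ with $g\in A_T$ and $U\subsetneq T$, ordered by reverse inclusion. If $|T|=1$, it is a discrete set. A simplicial complex is \textbf{systolic} if it is connected and simply connected, and its links are flag and have no induced cycles of length $4$ or $5$. A subcomplex is \textbf{$3$-convex} if it is full and contains each geodesic of length $2$ whose endpoints it contains. We use the following two results.

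\begin{theorem}[{\cite[Section~2 and Theorem~B]{CMV}}]\label{thm:CMV}
The link of the simplex $gA_U$ in $X_T$ is naturally isomorphic to $X_U$. If $A_T$ is of large type and $|T|\geq3$, then $X_T$ is systolic.
\end{theorem}

\begin{theorem}[{\cite[Section~4 and Lemma~7.2]{JS}}]\label{thm:JS}
Let $f\colon Q\to X$ be a non-degenerate simplicial map from a connected complex to a finite-dimensional systolic complex. Suppose that, for every non-empty simplex $\sigma$ of $Q$, the map $f$ embeds the link of $\sigma$ as a $3$-convex subcomplex of the link of $f(\sigma)$. Then $f$ is an embedding with $3$-convex image.
\end{theorem}

In the form given in \cite{JS}, such a map extends to a covering of $X$ by a complex that deformation retracts onto $Q$. This covering is an isomorphism because $X$ is simply connected. The image of $Q$ is then connected and locally $3$-convex, and so it is $3$-convex.

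\begin{proof}[Proof of Theorem~\ref{thmB}]
Reading labels gives a homomorphism $\pi_1(Z)\to A_S$. Let $H$ be its image, and let $\widetilde Z$ be the cover of $Z$ corresponding to its kernel. There is a label-preserving map $f$ from $\widetilde Z$ to the Cayley graph of $A_S$, which is injective on each fibre of $\widetilde Z\to Z$. We show that $f$ is injective. Then every path of $Z$ whose label is trivial in $A_S$ is closed, so $Z$ embeds in the Schreier graph of $H\backslash A_S$.

Let $\Lambda$ be a $T$-component of $\widetilde Z$, with $T\neq\emptyset$. Define a complex $X(\Lambda)$ whose cells are the pairs $(U,\Lambda')$, where $U\subsetneq T$ and $\Lambda'$ is a $U$-component of $\Lambda$. The faces of this cell are the pairs $(U'',\Lambda'')$ with $U\subset U''$ and $\Lambda'\subset\Lambda''$. Each cell is a simplex, and the top-dimensional cells are the vertices of $\Lambda$. If $U\neq\emptyset$, the link of $(U,\Lambda')$ is $X(\Lambda')$.

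After a left translation, $f$ sends $\Lambda$ into $A_T$ and induces a non-degenerate map $X(\Lambda)\to X_T$. On the link of $(U,\Lambda')$, this is the corresponding map $X(\Lambda')\to X_U$.

\medskip\noindent
\emph{Claim.} The map $X(\Lambda)\to X_T$ is an embedding with $3$-convex image.

\medskip
We argue by induction on $|T|$. If $|T|=1$, then $\Lambda$ is connected and immersed in a line, so it is embedded.

Let $T=\{s,t\}$. Suppose that $u,u'\in\Lambda$ and $f(u')=f(u)w$, where $w$ is a reduced word in $s^{\pm1},t^{\pm1}$ with at most three syllables. Then $w$ labels a path in $\Lambda$ from $u$ to $u'$. If $st$ is not an edge of $\Gamma$, this holds because $\Lambda$ is immersed in a tree. If it is an edge, convexity shows that $w$ labels a path between the images of $u$ and $u'$ in $Z$. The lift starting at $u$ ends in the fibre of $u'$, at a vertex with the same image under $f$, so it ends at $u'$.

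The empty word now gives injectivity on the edges of $X(\Lambda)$, and the words $s^i$ and $t^i$ give injectivity on its vertices. The words $s^it^j$ show that the image is full. Finally, suppose that distinct vertices $f(u)\langle s\rangle$ and $f(u')\langle s\rangle$ have a common neighbour $f(u)s^i\langle t\rangle$. Then $f(u')=f(u)s^it^js^l$ with $j\neq0$, so this neighbour lies in the image. The same holds with $s$ and $t$ exchanged.

Let $|T|\geq3$. By induction, each link of $X(\Lambda)$ embeds as a $3$-convex subcomplex of the corresponding link of $X_T$. Two cells with the same vertices have the same image, so they coincide, by injectivity on the link of one of these vertices. Thus $X(\Lambda)$ is a simplicial complex. It is connected because $\Lambda$ is, and Theorems~\ref{thm:CMV} and~\ref{thm:JS} give the claim.

\medskip
For $T=S$, injectivity on the top-dimensional cells says that $f$ is injective.
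\end{proof}

\section{The invariant in large type}\label{sec:large}

The remaining part of Theorem~\ref{thmA} rests on the following proposition.

\begin{proposition}\label{prop:large}
Let $A_S$ be of large type. If $S_\chi=S$ and there is a $\chi$-cut, then $[\chi]\notin\Sigma^1(A_S)$.
\end{proposition}

Fix a $\chi$-cut. An edge of $\Gamma$ is a \textbf{cut edge} if it joins two different parts. Cut edges are dead, so their labels are at least $4$. We first build an $S$-graph $Z_0$ containing a ray with distinct axes. It may fail to be convex along cut edges labelled $4$, so we enlarge it twice before applying Theorem~\ref{thmB}.

\paragraph{The initial graph.}
For each part $C$ and each $r\in L$, take a vertex $\ell_C(r)$ of \textbf{height} $r$. For $r\geq0$, identify all the vertices $\ell_C(r)$ to one vertex $\ell(r)$. For each $s\in C$ and $r\in L$, add an edge labelled $\bar s$ from $\ell_C(r)$ to $\ell_C(r+\chi(\bar s))$. For fixed $C$, these edges form the Schreier graph $\ell_C$ of an $A_C$-set.

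For $\lambda>0$ and distinct parts $C,C'$, the pair $(C\cap\chi^{-1}(\lambda),C'\cap\chi^{-1}(-\lambda))$ is $2$-separable by Remark~\ref{rem:sep}. If it has an edge, we call it a \textbf{box} of depth $2$ and value $\lambda$. Inductively, for each box $(I,J)$ of depth $n$, fix a partition showing that it is $n$-separable. Its \textbf{children} are the pairs $(I\cap D,J\cap D')$, with $D\neq D'$, that have an edge. They are boxes of depth $n+1$ and of the same value. We regard the boxes as the nodes of a finite forest.

For each box $R$ of value $\lambda$, each part $D$ of $R$ and each $r\in L\cap[-\lambda,0)$, add a vertex $w(R,D,r)$. Its height is $r+\lambda$ if the depth of $R$ is even, and $r$ otherwise. For each $s\in D$, add a \textbf{box edge} $e(R,s,r)$. One of its ends, the \textbf{tip}, is $w(R,D,r)$. The other, the \textbf{foot}, is defined as follows.
\begin{itemize}
\item If $R$ has depth $2$ and comes from $(C,C')$, the foot is $\ell_{C'}(r)$ for $s\in C$, and $\ell_C(r)$ for $s\in C'$.
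\item If $R$ is the child of $R^*$ given by the parts $D_1,D_2$, the foot is $w(R^*,D_2,r)$ for $s\in D_1$, and $w(R^*,D_1,r)$ for $s\in D_2$.
\end{itemize}
The edge is labelled $\bar s$ from its lower end to its higher end. Call the resulting connected graph $Z_0$.

The vertex $w(R,D,r)$ is the tip of one edge for each letter of $D$. It is the foot of at most one edge for each other letter of $R$, and it meets no further edges. For $r<0$, the vertex $\ell_C(r)$ meets at most one box edge for each letter outside $C$, and none for the letters of $C$. Hence $Z_0$ is an $S$-graph. Every edge labelled $\bar s$ raises the height by $\chi(\bar s)$.

\begin{lemma}\label{lem:Z0}
Let $st$ be an edge of $\Gamma$ and let $K$ be an $\{s,t\}$-component of $Z_0$. Then one of the following holds.
\begin{enumerate}
\item $K$ is a plane, or it satisfies condition (1) or (2) of Lemma~\ref{lem:convex}.
\item The edge $st$ is a cut edge, with label $2k$, $s\in C$, $t\in C'$ and $\lambda=\chi(\bar s)$. For some $r\in[-\lambda,0)$, the graph $K$ is the union of:
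\begin{itemize}
\item the double edges joining the vertices $\ell(r+j\lambda)$, for $j\geq1$;
\item a cycle labelled $(\bar s\bar t^{-1})^n$ through $\ell_C(r)$, $\ell(r+\lambda)$ and $\ell_{C'}(r)$, where $n\geq2$ divides $k$;
\item two \textbf{tails}, through the vertices $\ell_C(r-j\lambda)$ and $\ell_{C'}(r-j\lambda)$, for $j\geq0$.
\end{itemize}
\end{enumerate}
In the second case we call $K$ \textbf{principal}.
\end{lemma}

\begin{proof}
If $s$ and $t$ lie in one part $C$, the components that meet $\ell_C$ are planes, and the others contain only box edges. The box edges at a given vertex all go up or all go down. So condition (1) of Lemma~\ref{lem:convex} holds for these other components when $\chi(s)=\chi(t)$.

Assume that $\chi(s)\neq\chi(t)$. Suppose that two box edges with letters $s$ and $t$ meet at a vertex that is the tip of one of them. Then the box of that edge contains both $s$ and $t$, and in particular $st$ is a cut edge. Apart from this situation, such edges meet only at a common foot.

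If $st$ is a cut edge, the boxes containing both letters form a chain $R_2,\dots,R_n$, where $R_i$ has depth $i$. The letters lie in different parts of $R_i$ for $i<n$, and in the same part of $R_n$. Thus $n$ divides $k$. The foot of $e(R_{i+1},s,r)$ is the tip of $e(R_i,t,r)$, and likewise with $s$ and $t$ exchanged. For each $r$, these box edges and the two edges entering $\ell(r+\lambda)$ from below form the stated cycle. Its component is as described in the second case, and these components contain all the $s$-edges of $\ell_C$ and all the $t$-edges of $\ell_{C'}$.

Each remaining component consists of box edges that meet only at their feet, so it has at most two edges.
\end{proof}

We attach a plane $O(K)\supset K$ to each component in Lemma~\ref{lem:Z0}. In the first case we take $K$ itself or $O_K$, and $K$ is convex in it.

Let $K$ be principal. Complete each tail edge, using new vertices, to a polygon labelled $(\bar s\bar t^{-1})^k$. Count the double edges and the cycle of $K$ as polygons too. Each vertex now lies on two polygons, one above and one below it, or on just one. At each vertex of the latter kind, attach a new polygon labelled $(\bar s\bar t^{-1})^k$ on the missing side, and repeat indefinitely. In the limit, $s$ and $t$ act as permutations and $(\bar s\bar t^{-1})^k$ acts trivially. So $(st)^k$ and $(ts)^k$ both act trivially, and we obtain a plane $O(K)$. The polygons are arranged in a tree-like way, so they are its only embedded cycles.

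\begin{lemma}\label{lem:principal}
If $K$ is principal, a detour in $O(K)$ exists only when $k=2$. Each detour then consists of the three other sides of the square attached to a tail edge.
\end{lemma}

\begin{proof}
A polygon not contained in $K$ has at least four syllables, so a detour has no closed subpath. Together with an embedded path in $K$, it therefore forms a polygon. This polygon shares an edge with $K$ without being contained in $K$, so it is attached to a tail edge. The detour then has $2k-1$ syllables, which forces $k=2$.
\end{proof}

We call the middle edge of such a detour a \textbf{rung}. It carries the same letter as the tail edge.

\paragraph{The first enlargement.}
The height function extends to each plane $O(K)$, so all its lines are bi-infinite. There are no detours with one or two syllables. Hence a line that meets $K$ does so in a connected subgraph, and two lines that meet $K$ can cross only inside $K$.

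For each $s\in S$, extend every $\{s\}$-component of $Z_0$ to a bi-infinite $s$-line, using new vertices. Components reduced to a vertex are included. Call these lines \textbf{primary}, and call their new vertices \textbf{junctions}.

Next, for each edge $st$ of $\Gamma$ and each $\{s,t\}$-component $K$ of $Z_0$, glue in $O(K)$, identifying its lines that meet $K$ with the corresponding primary lines. By the remarks above, this identifies two isomorphic subgraphs. Call the result $Z_1$, and call the other lines of the planes $O(K)$ \textbf{secondary}.

A vertex of $Z_0$ lies on one line for each letter. A junction lies on a single primary line, say an $s$-line, and on one secondary $t$-line for each neighbour $t$ of $s$ in $\Gamma$. Every other vertex belongs to just one of the planes. Thus $Z_1$ is an $S$-graph.

If a secondary line contains two junctions, the segment between them is the middle syllable of a detour. By Lemma~\ref{lem:principal}, we obtain:
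\begin{quote}
$(*)$ A secondary line contains at most one junction, unless it contains a rung. In that case its only junctions are the two ends of the rung.
\end{quote}

Consider a rung with letter $x\in C$, in a plane of type $sx$. Then $s\notin C$, and the ends of the rung are
$$u=\ell_C(r)\,\bar s^{-1},\qquad u'=\ell_C(r-\chi(\bar s))\,\bar s$$
for some $r<0$. A junction determines its primary line, and it has at most one neighbour in $Z_0$. So each of $u,u'$ determines the other, independently of $x$.

If $t$ is adjacent in $\Gamma$ to both $s$ and $x$, we call the union of the $x$-lines and $t$-lines through $u$ and $u'$ a \textbf{ladder} of type $xt$. A \textbf{cross} is a union of two lines meeting at one vertex. A \textbf{comb} is a line together with disjoint lines carrying a second letter, each meeting it once. Reduced paths have at most two syllables in a cross, and at most three in a comb.

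\begin{lemma}\label{lem:Z1}
For an edge $xt$ of $\Gamma$, every $\{x,t\}$-component of $Z_1$ is a plane, a vertex, a line, a cross or a ladder. It is convex, except possibly when it is a ladder and $xt$ is not a cut edge.
\end{lemma}

\begin{proof}
Consider a component that is not one of the glued planes. Its lines are secondary and come from planes of types other than $xt$. An $x$-line and a $t$-line in it therefore come from different planes, and they can meet only at junctions. If two of them meet at $u$, then $(*)$ shows that the component is a ladder or a cross, according to whether or not there is a rung at $u$ with letter $x$ or $t$.

All rungs with given ends have their letters in one part. So if $xt$ is a cut edge, a ladder of type $xt$ contains only one rung and is a comb. In that case $m_{xt}\geq4$. The statement now follows from Lemma~\ref{lem:convex}.
\end{proof}

\paragraph{The second enlargement.}
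Consider a ladder of type $xt$ with $x,t$ in one part $C$, and let $u,u'$ and $s\notin C$ be as above. Its rungs form a graph $K'$. This is either a single edge, or a double edge with $\chi(x)=\chi(t)=-\chi(s)$. By Lemma~\ref{lem:convex}, $K'$ is convex in $O_{K'}$. The height function extends to $O_{K'}$, so the lines of this plane are bi-infinite. Those that meet $K'$ form a copy of the ladder, and each other line meets this copy in at most one vertex.

Glue in $O_{K'}$ along each such ladder. Call the result $Z_2$, and call the lines added at this step \textbf{tertiary}. Note that every plane added at this step has both its letters in one part.

Let $v\neq u,u'$ be a vertex of the ladder, say on an $x$-line. By $(*)$ it is not a junction, so in $Z_1$ it lies only in a plane of type $sx$ and has no $t$-edge. It receives one $t$-line from $O_{K'}$. It receives no other, because no plane of type $st$ is added. The same holds with $x$ and $t$ exchanged, so $Z_2$ is a connected $S$-graph.

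\begin{lemma}\label{lem:Z2}
For each edge $tt'$ of $\Gamma$, every $\{t,t'\}$-component of $Z_2$ is convex.
\end{lemma}

\begin{proof}
Let $M$ be such a component, other than a vertex or a plane. If it has no tertiary line, then it is a component of $Z_1$ that was not filled in, and Lemma~\ref{lem:Z1} applies.

Otherwise we may assume that $M$ contains a tertiary $t$-line, coming from a plane of type $xt$ with $x,t\in C$ and $x\neq t'$. This line meets $Z_1$ in at most one vertex $v$, and its other vertices have no $t'$-edges. So either $M$ is this line, or a $t'$-line passes through $v$. In $Z_1$, the vertex $v$ lies only in a plane of type $sx$, with $s\notin C$. If the $t'$-line is tertiary, it comes from a plane of type $xt'$ or $st'$, and $M$ is a cross.

The remaining case is that $t'=s$ and $M$ contains the secondary $s$-line $\Lambda$ through $v$. We examine the $t$-lines that cross $\Lambda$.
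\begin{itemize}
\item A $t$-line crossing $\Lambda$ away from the junctions is tertiary and lies in a plane of type $xt$. Its other vertices are outside $Z_1$ and have no $s$-edges.
\item A junction of $\Lambda$ lies on a primary $x$-line. So the $t$-line through it is secondary and lies in a plane of type $xt$. As $xt$ is not a cut edge, this line has no rung, and hence no second junction. Its other vertices therefore have no $s$-edges in $Z_1$. They acquire none in $Z_2$, since no plane of type $sx$ or $st$ is added.
\end{itemize}
Thus $M$ is a comb. Since $st$ is a cut edge, we have $m_{st}\geq4$. In all cases $M$ is convex by Lemma~\ref{lem:convex}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
By Lemma~\ref{lem:Z2} and Theorem~\ref{thmB}, the graph $Z_2$ embeds in the Schreier graph of an $A_S$-set. The map $r\mapsto\ell(r)$ is a ray in this set, and the axis of $s\in C$ is $r\mapsto\ell_C(r)$. There are at least two parts, so the axes are not all equal and the ray does not extend. We conclude by Lemma~\ref{lem:ray}.
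\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
If $S_\chi$ is dominant and there is no $\chi$-cut, then $[\chi]\in\Sigma^1(A_S)$ by Proposition~\ref{prop:cut}. If $S_\chi$ is not dominant, then $[\chi]\notin\Sigma^1(A_S)$ by \cite{Meier,MMV}. If there is a $\chi$-cut, apply Proposition~\ref{prop:large} to $A_{S_\chi}$ and then use Lemma~\ref{lem:retract}.
\end{proof}

\section{Artin groups without the label 4}\label{sec:four}

We return to an arbitrary Artin group and prove Theorem~\ref{thmC}. The counterpart of Proposition~\ref{prop:large} is the following.

\begin{proposition}\label{prop:four}
Suppose that $S_\chi=S=S_1\sqcup S_2$, with $S_1,S_2$ non-empty, and that every edge of $E(S_1,S_2)$ is dead and has label at least $6$. Then $[\chi]\notin\Sigma^1(A_S)$.
\end{proposition}

\begin{proof}
Let
$$G=(A_{S_1}*A_{S_2})\big/\big\langle\!\big\langle (\bar s\bar t^{-1})^{m_{st}/2}\;:\;st\in E(S_1,S_2)\big\rangle\!\big\rangle .$$
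This is a quotient of $A_S$ through which $\chi$ factors. Let $Z=\ell_{S_1}\cup\ell_{S_2}$ be defined as in Section~\ref{sec:large}, with no box edges. Call a vertex of $Z$ \textbf{low} if its height is negative, and \textbf{high} otherwise. All edges at a low vertex have their letters in the same set $S_i$.

We show that every path in $Z$ whose label is trivial in $G$ is closed. Then $Z$ embeds in the Schreier graph of $H\backslash G$, where $H$ is the image of $\pi_1(Z)$. This $A_S$-set contains a ray with distinct axes, so Lemma~\ref{lem:ray} gives the result.

We use van Kampen diagrams over $G$ with two kinds of faces; see \cite[Chapter~V]{LS} for the standard operations on diagrams. A \textbf{parabolic} face is labelled by a word in one set $S_i^{\pm1}$ that is trivial in $A_{S_i}$. A \textbf{dead} face is labelled by one of the words $(\bar s\bar t^{-1})^{m_{st}/2}$ above.

Call a word \textbf{bad} if it is trivial in $G$ and
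\begin{enumerate}
\item[(i)] it labels a non-closed path in $Z$, or
\item[(ii)] it is a word in one set $S_i^{\pm1}$ that is non-trivial in $A_{S_i}$.
\end{enumerate}
Suppose that bad words exist. Among all diagrams for all bad words, choose a diagram $D$ with the fewest edges, and let $w$ be its boundary word. Fix a path $\gamma$ in $Z$ labelled $w$. In case (i) we take it non-closed. Its endpoints are then distinct and of equal height, so they are low. In case (ii) we take it in $\ell_{S_i}$, far enough down that all its vertices are low.

\medskip\noindent
\emph{Claim 1.} The diagram $D$ is a disc.

\smallskip
It is not a point or a single edge, since $w$ is bad. So if it is not a disc, it splits at a cut vertex into smaller diagrams for words $w_2$ and $w_1w_3$, where $w=w_1w_2w_3$. In case (i), either the subpath labelled $w_2$ is not closed, or deleting it leaves a non-closed path. In case (ii), one of the two words is non-trivial in $A_{S_i}$. Either way, minimality is contradicted.

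\medskip\noindent
\emph{Claim 2.} Every boundary edge of $D$ lies on a dead face, and no edge of $\gamma$ joins two high vertices.

\smallskip
Deleting a boundary edge and its face replaces a letter of $w$ by the rest of the label of that face. If the face is parabolic, the new word is still bad, because $\ell_{S_i}$ is a Schreier graph of $A_{S_i}$. Suppose that the face is dead and the edge of $\gamma$ joins two high vertices. Then we are in case (i). These two vertices are joined by both an $\bar s$-edge and a $\bar t$-edge, so the new word labels a path with the same endpoints as $\gamma$. Both possibilities contradict minimality.

\medskip\noindent
\emph{Claim 3.} No edge has parabolic faces on both sides, and the labels of parabolic faces are cyclically reduced. No edge has dead faces with the same pair of letters on both sides.

\smallskip
Two distinct parabolic faces that share an edge can be merged by deleting it. Suppose that one parabolic face lies on both sides of an edge $e$. Its boundary then has the form $e\alpha e^{-1}\beta$, where $\alpha$ bounds an enclosed subdiagram. By minimality the label of $\alpha$ is not bad, so it is trivial in $A_{S_i}$. The label of $\beta$ is then trivial as well, and we can delete $e$ together with this subdiagram. Consecutive inverse letters on a parabolic face can be removed by folding.

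The boundary of a dead face traverses all edges with a given letter in the same direction, so the face cannot lie on both sides of an edge. Two dead faces with the same letters that share an edge are mirror images, and they can be cancelled. Each of these operations reduces the number of edges, which proves the claim.

\medskip
Orient every edge of $D$ in the direction in which it reads $\bar s$. A corner is \textbf{monotone} if one of its edges points towards its vertex and the other points away. Give the angle $\pi/3$ to monotone corners and $2\pi/3$ to all others. Dead faces have no monotone corners. The combinatorial Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
\sum_{F}\big(\angle F-(|F|-2)\pi\big)+\sum_{v\text{ interior}}(2\pi-\angle v)+\sum_{v\in\partial D}(\pi-\angle v)=2\pi,
\end{equation}
where $\angle$ denotes the sum of the angles in a face or at a vertex, and $|F|$ is the length of the face $F$. We estimate the three sums in turn.

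\medskip\noindent
\emph{Faces.} A face of length at least $6$ contributes at most $0$. This covers all dead faces. The assignment $\bar s\mapsto1$ defines a character of $A_{S_i}$, because $\chi$ is constant along edges with odd label. So the label of a parabolic face has exponent sum zero in the letters $\bar s$, and its length is even. Length $2$ is impossible, since distinct generators have distinct images in the Coxeter group.

Suppose that a face of length $4$ has no monotone corner. Its label is a cyclically reduced word $\bar s\bar t^{-1}\bar u\bar v^{-1}$. In the Coxeter group we get $st=vu$, which forces $u=s$, $v=t$ and $m_{st}=2$. The label then equals $\bar s^2\bar t^{-2}$, which is non-trivial in $A_{\{s,t\}}\cong\mathbb Z^2$. This is a contradiction. So each face of length $4$ has two monotone corners and contributes $0$.

\medskip\noindent
\emph{Interior vertices.} The two edges of a parabolic corner have letters in the same $S_i$, while those of a dead corner do not. Together with Claim 3, this excludes interior vertices of valence $1$ or $2$. So $\angle v\geq2\pi$ if $v$ has no monotone corner. Otherwise $v$ has at least two monotone corners, because their number is even. They are parabolic, and no two parabolic corners are consecutive, so $v$ also has at least two dead corners. Again $\angle v\geq2\pi$.

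\medskip\noindent
\emph{Boundary vertices.} By Claim 2, the first and last corners at a boundary vertex are dead. So each boundary vertex contributes at most $\pi/3$. At a low vertex other than the base point, the two boundary edges have letters in the same $S_i$. The first and last corners are then distinct, and the contribution is at most $-\pi/3$. The base point is low and high vertices are never consecutive, so there are at least as many low vertices as high ones. The third sum is therefore at most $2\pi/3$.

\medskip
These estimates contradict \eqref{eq:GB}. Hence there are no bad words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
If the living subgraph is connected, there is no $\chi$-cut, so Proposition~\ref{prop:cut} gives one implication. Dominance is necessary by \cite{Meier,MMV}. If the living subgraph is disconnected, let $S_1$ be the vertex set of one of its components, and let $S_2=S_\chi\setminus S_1$. The edges of $E(S_1,S_2)$ are dead, so by hypothesis their labels are at least $6$. Apply Proposition~\ref{prop:four} to $A_{S_\chi}$ and then use Lemma~\ref{lem:retract}.
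\end{proof}

\section{Kernels and commutator subgroups}\label{sec:comm}

We finish with the consequences for finite generation, including Theorem~\ref{thmD}.

\begin{corollary}\label{cor:spheres}
Let $A_S$ be of large type. The complement of $\Sigma^1(A_S)$ is a finite union of rational subspheres, computable from $\Gamma$. There is an algorithm which, given a graph $\Gamma$ of large type and a homomorphism $A_S\to\mathbb Z^d$, decides whether its kernel is finitely generated.
\end{corollary}

\begin{proof}
We list finitely many rational subspaces of $\operatorname{Hom}(A_S,\mathbb R)$. For each $v\in S$, take the characters that vanish on $v$ and on all its neighbours. Next, consider each partition of a subset $T\subset S$ into at least two parts, any two of which form a $2$-separable pair. Let $V$ be the space of characters that vanish outside $T$ and satisfy $\chi(s)+\chi(t)=0$ for every edge $st$ between different parts. Add $V$ to the list if it contains a character with $S_\chi=T$. Such characters are then dense in $V$, and the partition is a $\chi$-cut for each of them.

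By Theorem~\ref{thmA} and the openness of $\Sigma^1(A_S)$, the spheres of these subspaces make up exactly its complement. By the criterion of \cite{BNS}, a kernel is finitely generated if and only if no non-zero character vanishing on it lies in one of the listed subspaces. All these conditions can be checked by linear algebra over $\mathbb Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
The commutator subgroup is finitely generated exactly when $\Sigma^1(A_S)$ is the whole sphere. Characters correspond to functions on $S$ that are constant on odd components. Write $\chi_O$ for the indicator function of an odd component $O$.

Suppose that $\Sigma^1(A_S)$ is the whole sphere. The characters $\chi_O$ show that every odd component is dominant. Let $O\neq O'$ be odd components and put $\chi=\chi_O-\chi_{O'}$. In the first case, $(O,O')$ is not $2$-separable, for otherwise $\{O,O'\}$ would be a $\chi$-cut, contrary to Theorem~\ref{thmA}. In the second case, Theorem~\ref{thmC} provides an edge from $O$ to $O'$ that is not dead. Its label is even, so it equals $2$.

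Conversely, assume the stated conditions and let $\chi\neq0$. The set $S_\chi$ contains an odd component, so it is dominant. In the first case, the parts of a $\chi$-cut would be unions of odd components. Two odd components in different parts would then form a $2$-separable pair, by Remark~\ref{rem:sep}. So there is no $\chi$-cut, and Theorem~\ref{thmA} applies. In the second case, the edges with odd label or with label $2$ already connect the living subgraph, and Theorem~\ref{thmC} applies.
\end{proof}

\end{document}
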